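\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}
\newtheorem*{thm}{Theorem}
\newtheorem*{thmp}{Theorem$'$}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title{One vertical strip controls the Bunimovich stadium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Burq and Zworski proved that the eigenfunctions of the Bunimovich stadium keep a fixed share of their mass in any neighbourhood of the wings. We prove that they keep a fixed share in every vertical strip of the rectangle, however thin and wherever it is placed. For a neighbourhood of a single point of a flat side we obtain the lower bound $c/\log\lambda$. Both results hold for every stadium and every eigenfunction.
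\end{abstract}
\maketitle

A ball on a chaotic billiard table visits every part of the table, unless it has been aimed with infinite care. A wave cannot be aimed so well, and one expects it to have fewer places in which to hide. The waves in question are the solutions of
\[
(-\Delta-\lambda^2)u=0\ \text{ in }\Omega,\qquad u|_{\partial\Omega}=0,\qquad \int_\Omega|u|^2=1,
\]
and the best known test case is the stadium
\[
\Omega=\{X\in\RR^2:\dist(X,[-a,a]\times\{0\})<1\},\qquad a>0.
\]
It consists of the rectangle $R=(-a,a)\times(-1,1)$ and two half discs, the wings. Its billiard is ergodic \cite{Bu}, and so most eigenfunctions equidistribute \cite{GL},\cite{ZZ}. The vertical bouncing ball orbits in $R$ are responsible for exceptions. Hassell \cite{Ha} showed that exceptions occur for almost every length, and Li and Zworski \cite{LZ} recently found eigenfunctions concentrating in the rectangle for almost every horizontal stretching of the table.

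Much less is known about \emph{all} eigenfunctions. Burq and Zworski bounded the mass from below, independently of $\lambda$, in any neighbourhood of the wings \cite{BZ05}, and even in any neighbourhood of the two vertical sides of $R$ \cite{BZ04}. For the wings themselves there are bounds which decay like powers of $\lambda$ -- see \cite{BHW},\cite{HM},\cite{Ch}. In all these results the observed region touches both ends of the rectangle. By contrast, on a compact surface of negative curvature any open set will do \cite{DJ},\cite{DJN}. We show that in the stadium neither the wings nor the ends of the rectangle need to be observed.

\begin{thm}
Let $u$ be a normalized eigenfunction of the stadium with eigenvalue $\lambda^2$.

{\rm (i)} There is $c>0$, depending only on $a$, such that for every measurable $E\subset(-a,a)$,
\[ \int_{E\times(-1,1)}|u|^2\,dxdy\ \geq\ c\,|E|^3 .\]

{\rm (ii)} If $\omega$ is any neighbourhood of a point on a flat side, there is $c>0$, depending only on $a$ and $\omega$, such that
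\[ \int_{\omega\cap\Omega}|u|^2\,dxdy\ \geq\ \frac{c}{\log(2+\lambda)} .\]
\end{thm}

A neighbourhood of a vertical side of $R$ contains a strip, so (i) includes both results of Burq and Zworski. The third power is the one shown near $x=a$ by the profile $\cos(\pi x/2a)$ expected of a bouncing ball mode. A more precise version, with a right hand side in the equation, is Theorem$'$ below. The statement one would most like is a uniform bound for every open set meeting $R$. We do not prove that, and we return to it at the end.

The difficulty in (i) is that a wave might cling to the last bouncing ball orbit, $x=a$, where the curvature of the boundary jumps. We exclude this by magnifying at the scale $\lambda^{-1/2}$ and using the monotonicity of horizontal momentum, an idea which goes back to Rellich and Morawetz (see \cite{CD} for its use in waveguides). Only Propositions 1 and 2 are needed for (i).

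In (ii) the unobserved rays also form a fractal set, which may pass through the jumps of curvature. The strategy of playing porosity in the future against porosity in the past is that of Bourgain, Dyatlov, Jin and Nonnenmacher \cite{BD},\cite{DJ},\cite{DJN}, and was applied to smooth open systems by Vacossin \cite{Va}. Our billiard map is only Lipschitz, so we replace long time propagation by a random orbit. It comes from a transport estimate in the spirit of Golse and Paul \cite{GP}. The role of the fractal uncertainty principle is played by Beurling's gap theorem.

\medskip
We start with the rays. Put $e=(\cos\theta,\sin\theta)$, $e'=de/d\theta$, and let $z=(p,\theta)$ denote the oriented line $r\mapsto pe'+re$. Let $M$ be the set of lines meeting $\Omega$, let $\Phi:M\to M$ be the reflection at the exit point, and let $d=d(z)$ be the cosine of the angle of incidence there. We write $\cB$ for the vertical lines with $|x|\le a$, and $S$ for the lines which exit through one of the four \emph{junctions} $(\pm a,\pm1)$. The map $\Phi$ preserves area, is locally bi-Lipschitz, and is smooth up to $S$ from either side.

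A tangent vector $w=(w_1,w_2)=(\delta p,\delta\theta)$ describes a line with transversal displacement $q=w_1+rw_2$ and slope $\dot q=w_2$. At a reflection
\begin{equation}\label{eq:kick}
(q,\dot q)\longmapsto-(q,\dot q-V'(q)),\qquad V(q)=\mathsf k\,q^2/d,
\end{equation}
where $\mathsf k\in\{0,1\}$ is the curvature. This gives the tangent map $A_z$ of $\Phi$. If $z\in S$, then $\mathsf k$ depends on the sign of $q$ and $A_z$ is piecewise linear.

The unit disc tangent to $\partial\Omega$ from inside lies in $\Omega$. Hence the distances $t_1,t_2$ from a reflection point to the midpoints of the adjacent chords are at least $d$. If $(q,\dot q)$ is measured at midpoints, the matrix of $A_z$ is, up to sign,
\begin{equation}\label{eq:mat}
\begin{pmatrix}1&t_1+t_2\\0&1\end{pmatrix}\quad\text{or}\quad
\begin{pmatrix}1&t_2-d\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\2/d&1\end{pmatrix}
\begin{pmatrix}1&t_1-d\\0&1\end{pmatrix}.
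\end{equation}
Thus the cone $\cC=\{q\dot q>0\text{ at the midpoint}\}$ is mapped into itself, as in \cite{Bu},\cite{Wo}. Nonzero tangent vectors of $S$ have $q\dot q<0$, while those of $\Phi S$ lie in $\cC$.

An orbit outside $\cB$ cannot stay in one closed half disc. It therefore crosses the whole rectangle, and it also hits an open arc. For a nonvertical chord meeting $R$ the half length is strictly larger than $d$.

\medskip
We turn to the waves. Let $h=1/\lambda\to0$ along a sequence, and let
\begin{equation}\label{eq:u}
u\in H^2\cap H^1_0(\Omega),\qquad(-\Delta-\lambda^2)u=f,\qquad\|u\|+\|f\|\le C .
\end{equation}
We pass to subsequences freely. Let $\gamma(s)$ parametrize $\partial\Omega$ counterclockwise by length, and let $n$ be the outer normal. By Rellich's identity, $\psi=h\partial_nu$ is bounded in $L^2(\partial\Omega)$. We test it against the Gaussian beams
\[
v_z(X)=\frac{h^{-3/4}}{\sqrt{2\pi}\,\pi^{1/4}}\int_\RR e^{i(X\cdot e(\alpha)-p(\alpha-\theta))/h}\,e^{-(\alpha-\theta)^2/2h}\,d\alpha ,
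\]
which solve the Helmholtz equation exactly. Put $g_w(q)=\pi^{-1/4}e^{iw_2q-(q-w_1)^2/2}$ and $D=-i\partial_q$. The transform $\cV g(w)=\ang{g,g_w}$ is an isometry from $L^2(\RR)$ into $L^2(dw/2\pi)$. For bounded $w$ and $X=re+(p+\sqrt h\,q)e'\in\overline\Omega$, the substitution $\alpha=\theta+\sqrt h\,t$ gives
\begin{equation}\label{eq:beam}
v_{z+\sqrt hw}(X)=h^{-1/4}e^{ir/h+ipw_2/\sqrt h}\Big((e^{-irD^2/2}g_w)(q)+O(\sqrt h\ang q^{-\infty})\Big),
\end{equation}
and the remainder may be differentiated in $r$ and $q$. Estimates are uniform for $z$ in compact subsets of $M$, and $L^2$ norms on $M$ refer to $dz/2\pi h$.

A \emph{packet of order $m$} centred at $(s_0,\sigma_0)$ is a function on $\partial\Omega$ of the form
\[\varphi(s_0+\sqrt h\,t)=h^{-1/4}e^{i\sigma_0t/\sqrt h}G(t),\]
where $G,G',\dots,G^{(m)}$ are measures whose absolute moments are all bounded uniformly in $h$. For two such packets, $m$ integrations by parts give
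\begin{equation}\label{eq:pack}
|\ang{\varphi_0,\varphi_1}|\le C_N\ang{(s_0-s_1)/\sqrt h}^{-N}\ang{(\sigma_0-\sigma_1)/\sqrt h}^{-m}.
\end{equation}
Since $\gamma''$ has bounded variation, $v_z|_{\partial\Omega}=v_z^++v_z^-$, where $v_z^+$ and $v_z^-$ are packets of order $3$ at the exit and entry points, with $\sigma=\gamma'\cdot e$. Their centres are locally bi-Lipschitz functions of $z$, and $v_z^+$ has the same centre as $v^-_{\Phi z}$. We define
\[
W(z)=\ang{\psi,v_z^+},\qquad W_z(w)=e^{ipw_2/\sqrt h}\,W(z+\sqrt hw),\qquad\mu_h=|W|^2\frac{dz}{2\pi h}.
\]
By \eqref{eq:pack} and Schur's test, packets of order $m\ge2$ with these centres satisfy Bessel's inequality. So $\mu_h$ is locally bounded, and we may assume that it converges vaguely to a measure $\mu$ on $M$. This is a version of the boundary measure of \cite{GL}.

For smooth real $\chi$, Green's formula reads
\begin{equation}\label{eq:green}
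\ang{\psi,\chi v_z}_{\partial\Omega}=-h\ang{f,\chi v_z}_\Omega-\ang{u,h[\Delta,\chi]v_z}_\Omega .
\end{equation}
If $F$ is supported in $\overline\Omega$, the trace theorem gives $\int_0^{2\pi}|\widehat F(\lambda e(\alpha))|^2d\alpha\le Ch\|F\|^2$. Hence $\ang{F,v_z}$ and $\ang{F,h\nabla v_z}$ are $O(\|F\|)$ in $L^2$. Taking $\chi=1$ we get $W=-\ang{\psi,v_z^-}+O(h)$ in $L^2$. Next suppose that the chord of $z_0$ meets an open set $\omega$. If $\chi$ passes from $0$ to $1$ along the chord inside $\omega$, we get a neighbourhood $O$ of $z_0$ with
\begin{equation}\label{eq:hole}
\mu_h(O)\le C\|u\|^2_{L^2(\omega\cap\Omega)}+Ch^2 .
\end{equation}

We say that a kernel $K(z,z')$ \emph{follows} a map $\Phi$ if, for every $\beta<2$, the integrals of $|K(z,z')|\ang{(z-\Phi z')/\sqrt h}^\beta$ in each variable are uniformly bounded. For bi-Lipschitz maps, products follow compositions and adjoints follow inverses.

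\begin{prop}\label{p:prop}
Let $M_1\subset M$ be compact and let $M_0$ be a compact subset of its interior. Define $K:L^2(M_1)\to L^2(\Phi M_1)$ by $K(z,z')=-d(z')\ang{v^+_{z'},v_z^-}$.

{\rm (a)} $K$ follows $\Phi$. Moreover $W=KW+O(\sqrt h)$ in $L^2(\Phi M_0)$, and $W=K^*W+O(\sqrt h)$ in $L^2(M_0)$.

{\rm (b)} For Lipschitz $b$ supported in $\Phi M_0$,
\[\Big|\int(b-b\circ\Phi)\,d\mu_h\Big|\le C\sqrt h\,{\rm Lip}(b).\]
In particular $\mu$ is invariant.

{\rm (c)} Suppose that $z\in M_0$, and that $z\in S$ or $\dist(z,S)/\sqrt h\to\infty$. In the variables and with the phases of $W_z$ and $W_{\Phi z}$, the kernel of $K$ is $\zeta_h\ang{U_zg_{w'},g_w}+o(1)$, locally uniformly. Here $|\zeta_h|=1$ and
\[U_z=\mathcal P\,e^{ir_2D^2/2}e^{-iV}e^{-ir_1D^2/2},\qquad\mathcal Pg(q)=g(-q),\]
where $r_1,r_2$ are the coordinates of the reflection point on $z$ and on $\Phi z$.
\end{prop}

\begin{proof}
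That $K$ follows $\Phi$ is \eqref{eq:pack}. We claim that for a packet $\varphi$ of order $3$ with the same centre as some $v_z^+$, $z\in M_0$,
\begin{equation}\label{eq:rec}
\ang{\psi,\varphi}=\int_{M_1}d(z')W(z')\ang{v_{z'}^+,\varphi}\frac{dz'}{2\pi h}+\ang{\psi_1,\varphi}+O(h),\qquad\|\psi_1\|=O(\sqrt h),
\end{equation}
where $\psi_1$ is the same for all centres near a given $(s_0,\sigma_0)$.

Take cutoffs $\chi(s)$ and $\chi_1(\theta)$, equal to $1$ near the corresponding point and direction, with $n(s)\cdot e(\theta)>0$ on their supports. Put
\[T\psi=\int\chi_1(\theta)\,(n\cdot e(\theta))\,\chi v_z\,\ang{\psi,\chi v_z}\frac{dp\,d\theta}{2\pi h},\]
where $p$ runs over $\RR$. Integrating in $p$ and then in $\theta$, we find that $T$ has the kernel
\[
\frac{\chi(s)\chi(s')}{2\pi h}\int e^{i(\gamma(s)-\gamma(s'))\cdot e(\alpha)/h}\big(\chi_1(\alpha)\,n(s)\cdot e(\alpha)+O(h)\big)d\alpha .
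\]
By nonstationary phase this is $O(h^{-1}\ang{(s-s')/h}^{-\infty})$. For the same reason, replacing $\gamma(s)-\gamma(s')$ by $(s-s')\gamma'(s')$ and $n(s)$ by $n(s')$ changes $T$ by $O(h)$ in norm. The substitution $\sigma=\gamma'(s')\cdot e(\alpha)$, $|d\sigma|=n\cdot e\,d\alpha$, then gives $T^*=\chi\,b(s,hD_s)\chi+O(h)$. Here $b$ is uniformly smooth and compactly supported in $\sigma$, and equals $1$ near $(s_0,\sigma_0)$.

The part of $\varphi$ with frequencies away from $\sigma_0/h$ has norm $O(h^{5/4})$, so $\ang{\psi,\varphi}=\ang{T\psi,\varphi}+O(h)$. Next, $(n\cdot e-d(z))v_z^+$ is $\sqrt h$ times a packet of order $2$. By Bessel's inequality, replacing $n\cdot e$ by $d(z)$ produces the term $\psi_1$. Finally, by \eqref{eq:pack}, lines whose centres are a fixed distance from that of $\varphi$ contribute $O(h^{5/4})$, so we can drop the cutoffs. This proves \eqref{eq:rec}.

Taking $\varphi=v^-_z$ gives the first identity in (a), since a pointwise error $O(h)$ is $O(\sqrt h)$ in $L^2$. Exchanging entry and exit gives the second, because $d$ is Lipschitz. Schur's test gives $\|bK-K(b\circ\Phi)\|\le C\sqrt h\,{\rm Lip}(b)$. Up to errors of that size,
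\[\ang{bW,W}\approx\ang{bKW,W}\approx\ang{(b\circ\Phi)W,K^*W}\approx\ang{(b\circ\Phi)W,W},\]
which is (b).

For (c), write the boundary near the reflection point as $\gamma(s_0)+\sqrt h\,t\gamma'-\frac12h\mathsf kt^2n+O(h^{3/2}t^3)$. To leading order, $q=d\,t$ for the incoming beam and $q=-d\,t$ for the outgoing one. The phases $r/h$ differ by $(r_1-r_2)/h-d\,\mathsf kt^2$. Inserting \eqref{eq:beam} in $K$ gives the formula.
\end{proof}

For $z\notin S$, $U_z$ is a metaplectic operator quantizing $A_z$. Now let $z_0$ be periodic, and let $A$ and $U$ be the products of the $A_z$ and of the $U_z$ over a period. Let $F_h$ be the restriction of $W_{z_0}$ to $|w|\le\epsilon_0/\sqrt h$, with $\epsilon_0$ small. We write
\[L^2_\beta=\ang w^{-\beta}L^2,\qquad\cH^\beta=\{g\in\mathcal S':\cV g\in L^2_\beta\},\]
so that $\cH^1=\{g\in L^2:qg,Dg\in L^2\}$. In the variable $w$, a kernel following $A$ is bounded on $L^2_\beta$ for $|\beta|<2$. Its \emph{far part} is its restriction to $|w-Aw'|\ge\epsilon(|w|+|w'|)$, for a fixed $\epsilon>0$. By Schur's test,
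\begin{equation}\label{eq:far}
\text{the far part maps $L^2_{-\beta}$ to $L^2_{\beta'}$ if }\ \beta,\beta'\ge0,\ \beta+\beta'<2 .
\end{equation}
The same holds for the rescaled return map, which is $Aw+O(\sqrt h|w|^2)$.

Suppose that $N_h\gg\sqrt h$ and that $F_h/N_h$ is bounded in $L^2_{-7/4}$. Large $w'$ contribute uniformly little to the identities in Proposition \ref{p:prop}(a), by \eqref{eq:far} with $\beta=15/8$. So part (c) gives, along a subsequence,
\begin{equation}\label{eq:lim}
F_h/N_h\to\cV g\ \text{ in }L^2_{\rm loc},\qquad Ug=\zeta g,\quad|\zeta|=1 .
\end{equation}
By Fatou's lemma, $\cV U^j\cV^*$ follows $A^j$ for every $j\in\mathbb Z$.

The last tool is the separation of variables used in \cite{BZ05}. In $R$ we write $u=\sum u_k(x)\sin\eta_k(y+1)$, $\eta_k=k\pi/2$, and similarly for $f$. Then
\[u_k''+\xi_k^2u_k=-f_k,\qquad\xi_k^2=\lambda^2-\eta_k^2,\]
and the numbers $\rho_k=\|u_k\|+\|f_k\|$ satisfy $\sum\rho_k^2\le C$. If $\xi_k^2=-\kappa_k^2<-1$ we call the mode \emph{evanescent} and write
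\begin{equation}\label{eq:ev}
u_k=B_ke^{\kappa_k(x-a)}+b_k,\qquad b_k=B_k'e^{-\kappa_k(x+a)}+\frac1{2\kappa_k}\int_{-a}^ae^{-\kappa_k|x-x'|}f_k(x')dx' .
\end{equation}
Here $|B_k|+|B_k'|\le C\kappa_k^{1/2}\rho_k$. For the other modes we put $b_k=u_k$. Variation of constants shows that $|b_k|\le C\rho_k$ on $[0,a]$ for every $k$. So only the terms with $B_k$ can concentrate at $x=a$. The equation in $R$ alone says nothing more about them.

\begin{prop}\label{p:edge}
For any sequence satisfying \eqref{eq:u}, the measure $\mu$ gives no mass to the two orbits $x=\pm a$.
\end{prop}

\begin{proof}
Splitting $u$ in two, we may assume that it is even or odd in $y$. It is then enough to consider the line $z_0$ running down $x=a$. Here $q=(x-a)/\sqrt h$ and
\[U=\big(e^{-iD^2/2}e^{-iq_+^2}e^{-iD^2/2}\big)^2 .\]
By \eqref{eq:kick}, the successive reflection points of an orbit of $A$ satisfy
\begin{equation}\label{eq:rec2}
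q_{j+1}-2q_j+q_{j-1}=-4(q_j)_+ .
\end{equation}
A nonzero solution is concave, and is either a negative constant or tends linearly to $-\infty$. So every direction has a conic neighbourhood which some $A^j$, $j\ge0$, maps into the interior of the sector $\Sigma=\{w_1\le-2|w_2|\}$. Finitely many such neighbourhoods cover all directions. For large $L$, Proposition \ref{p:prop}(a) and \eqref{eq:far} then give
\begin{equation}\label{eq:tail}
\|1_{|w|>L}F_h\|_{-7/4}\le C\|1_{\Sigma\cap\{|w|>cL\}}F_h\|_{-7/4}+CL^{-7/4}\|F_h\|_{-7/4}+C\sqrt h .
\end{equation}

The numbers $h\xi_k^2$ with $\eta_k\ge\lambda/2$ are at least $1$ apart. Put $\tilde\kappa_k=\sqrt h\,\kappa_k$. We may assume that $\tilde\kappa_k\ge c>0$ for all evanescent modes, with at most one exception $k=*$, for which $\tilde\kappa_*\to0$. If there is no exception we put $B_*=0$. The main point is that
\begin{equation}\label{eq:N}
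N_h:=h^{1/4}+\|F_h\|_{-7/4}+h^{1/4}|B_*|=O(h^{1/4}).
\end{equation}

We first describe $F_h$ in $\Sigma$. By \eqref{eq:pack} and \eqref{eq:rec}, a packet of order $3$ centred at the junction $(a,-1)$, with $\sigma=0$, satisfies
\begin{equation}\label{eq:junc}
|\ang{\psi,\varphi}|\le CN_h .
\end{equation}
By symmetry the same holds at $(a,1)$. Green's formula in the right wing, with the solution $\phi=e^{-\kappa_k(x-a)}\sin\eta_k(y+1)$, gives
\[2\kappa_kB_k=u_k'(a)+\kappa_ku_k(a)=h^{-1}\int_{\rm arc}\psi\phi\,ds+O(1).\]
On the arc, $\phi$ vanishes to second order at the junctions. So for $k\ne*$ the function $1_{\rm arc}\phi$ is $O(h^{1/4}\tilde\kappa_k^C)$ times a sum of two such packets, and
\begin{equation}\label{eq:B}
h^{1/4}|B_k|\le C\tilde\kappa_k^CN_h,\qquad k\neq*.
\end{equation}

Let $t$ be the length from $(a,-1)$ divided by $\sqrt h$. Let $\chi(t)$ be smooth, equal to $1$ for $t\le-2$ and to $0$ for $t\ge-1$. For $w\in\Sigma$ the corresponding beam is centred in $q\le-|w|/3$. By \eqref{eq:junc}, the part $(1-\chi)v^+$ contributes $O(N_h\ang w^{-\infty})$ to $F_h(w)$. Against $\chi v^+$, whose $L^1$ norm is $O(h^{1/4})$, we use $\psi=-\sum h\eta_ku_k$. There are four kinds of terms apart from the one with $B_*$.

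The terms with $B_k$, $k\ne*$, contribute $O(N_h\ang w^{-\infty}\sum\tilde\kappa_k^Ce^{-\tilde\kappa_k/2})$ by \eqref{eq:B}, and the sum is bounded. At most one $b_k$ has $|h\xi_k^2|<1/2$, and it contributes $O(h^{1/4})$. The remaining evanescent $b_k$ have norm $O(\kappa_k^{-2}\rho_k)$ on $(0,a)$ and together contribute $O(h)$.

Each remaining $b_k$ is a combination of $e^{\pm i\xi_kx}$ with coefficients $O(\rho_k)$, plus a term $O(\rho_k/\xi_k)$. If $\sigma=O(\sqrt h|w|)$ is the frequency of the packet, these modes contribute at most
\[Ch^{1/4}\sum\rho_k\Big(\ang{\sqrt h\,\xi_k-|\sigma|/\sqrt h}^{-2}+\xi_k^{-1}\Big)\le Ch^{1/4}\ang w^{1/2}.\]
Here we used the Cauchy--Schwarz inequality and the spacing of the $h\xi_k^2$. The $O(\lambda)$ modes with $\eta_k<\lambda/2$ are harmless, since for them the parenthesis is $O(h)$. Altogether, in $\Sigma$,
\begin{equation}\label{eq:sec}
F_h(w)=h^{1/4}B_*I_h(w)+O(h^{1/4}\ang w^{1/2})+O(N_h\ang w^{-\infty}).
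\end{equation}
The function $I_h$ is bounded. By \eqref{eq:beam}, up to a constant phase it tends pointwise to $\cV(e^{iD^2/2}\chi)=\cV\chi+O(\ang w^{-\infty})$.

Suppose now that \eqref{eq:N} fails, so that $h^{1/4}=o(N_h)$. By \eqref{eq:tail} and \eqref{eq:sec}, $\|1_{|w|>L}F_h\|_{-7/4}\le(CL^{-1/4}+o(1))N_h$. So the convergence in \eqref{eq:lim} holds in $L^2_{-7/4}$, and
\[g=\alpha\chi+g_1,\qquad\cV g_1=O(\ang w^{-\infty})\text{ in }\Sigma,\qquad\|\cV g\|_{-7/4}+|\alpha|=1 .\]
Since $U\chi-\chi\in\cH^1$, we have $Ug_1-\zeta g_1=\alpha(\zeta-1)\chi$ modulo $\cH^1$. On a thin sector around the negative $w_1$ axis, the transform of the left side is square integrable by \eqref{eq:far}, and $\cV\chi$ is not. Hence $\alpha(\zeta-1)=0$, and $g_1=\zeta^jU^{-j}g_1$ modulo $\cH^1$. We again move each direction into $\Sigma$ and use \eqref{eq:far}. This gives first $g_1\in L^2$, and then $g_1\in\cH^1$.

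For functions of this form define the momentum
\[P=\ang{Dg_1,g_1}+2\re\ang{\alpha D\chi,g_1}=\int_{\xi\ne0}\xi\big(|\hat g|^2-|\alpha\hat\chi|^2\big)d\xi ,\]
where the Fourier transform is unitary. Free propagation preserves $P$. Multiplying a profile $\phi$ by $e^{-iq_+^2}$ lowers it by $2\int q_+|\phi|^2$. As $Ug=\zeta g$, the profiles at both reflections vanish for $q>0$. The first of them then satisfies $e^{-2iD^2}\phi=\zeta\phi$, so $\hat\phi$ has discrete support. But $\hat\phi$ is the boundary value of a function holomorphic in a half plane. Hence $\phi=0$, so $g=0$ and $\alpha=0$. This contradiction proves \eqref{eq:N}.

By \eqref{eq:N}, $F_h\to0$ in $L^2_{\rm loc}$. The argument for \eqref{eq:tail}, now without weights, bounds the norm of $F_h$ on $L<|w|<\epsilon/\sqrt h$ by
\[C\|1_{\Sigma\cap\{cL<|w|<C\epsilon/\sqrt h\}}F_h\|+C/L+o(1).\]
Up to $O(\ang w^{-\infty})$, these beams live in the strip $a-C\epsilon<x<a-cL\sqrt h$. By \eqref{eq:green}, with a cutoff depending on $y$, the first term is at most $C/L+o(1)$ plus a constant times the norm of $u$ on that strip. By \eqref{eq:ev} and $B_*=O(1)$, the square of that norm is at most $C\epsilon+Ce^{-cL}$. Letting $L\to\infty$ and $\epsilon\to0$ we get $\mu(\{z_0\})=0$.
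\end{proof}

We now prepare for part (ii). By a \emph{hyperbolic set} we mean a compact invariant set $\cK\subset M\setminus\cB$. By the remarks after \eqref{eq:mat} and compactness, there is $N$ such that a product of $N$ consecutive matrices \eqref{eq:mat} along $\cK$ has all entries bounded below. This persists for sequences $Z_k$ close to $\cK$ with small jumps $Z_{k+1}-\Phi Z_k$.

For such a sequence let $A_k$ be the matrix at $Z_k$, and put $J_k=\|A_{k-1}\cdots A_0\|$. Since the entries of each matrix have one sign, there is $\Lambda>1$ with
\[\|A_{k-1}\cdots A_j\|\asymp J_k/J_j\ge c\Lambda^{k-j}.\]
Vectors in $\overline\cC$ are stretched by a factor of this size, and after $N$ steps they lie in a fixed narrower cone. If $\Delta_{k+1}=A_k\Delta_k+\epsilon_k$, Duhamel's formula gives
\begin{equation}\label{eq:duh}
|\Delta_k-A_{k-1}\cdots A_j\Delta_j|\le CJ_k\sum_{j\le i<k}|\epsilon_i|/J_i .
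\end{equation}
In particular, a perturbation of the matrices with small sum changes $J_k$ by a bounded factor.

\begin{prop}\label{p:per}
If $z_0\notin\cB$ is periodic, then $\mu_h\{|z-z_0|\le L\sqrt h\}\to0$ for every $L$.
\end{prop}

\begin{proof}
We use \eqref{eq:lim} with $N_h=1$, and must show that $g\in L^2$ is zero. After increasing the period, $A$ maps $\overline\cC\setminus0$ into $\cC$ and at least triples lengths there. Let $m(L)$ be the norm of $\cV g$ on $\overline\cC\cap\{|w|\ge L\}$. Since $\|\cV U^{-1}\cV^*\|\le1$, \eqref{eq:far} gives $m(L)\le m(2L)+CL^{-3/2}$. Hence $m(L)\le CL^{-3/2}$. The complementary cone is treated with $A^{-1}$, and so $g\in\cH^1$.

Consider the quantity $\re\ang{q\,\cdot,D\,\cdot}$ evaluated on the profile at the midpoint of each chord. Let $\phi$ be the profile just before a reflection, and put $D'=D-V'$. Since $qV'=\frac d2(V')^2$ on both sides of $q=0$, the increase from one midpoint to the next is
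\[t_1\|D\phi\|^2+t_2\|D'\phi\|^2-\tfrac d2\|(D-D')\phi\|^2\ \ge\ \tfrac d2\|(D+D')\phi\|^2 .\]
The total over a period is zero, so $(2D-V')\phi=0$. Then $|\phi|$ is constant, and $\phi=0$.
\end{proof}

An \emph{unstable curve} is a Lipschitz curve of positive length whose velocity stays in one of the two quadrants of $\overline\cC$. Such curves are transversal to $S$.

\begin{prop}\label{p:curve}
A hyperbolic set $\cK$ contains no unstable curve.
\end{prop}

\begin{proof}
We use the growth lemma argument of billiard theory \cite{CM}. Let $\Gamma\subset\cK$ be unstable. Cut its successive images where they meet $S$, and subdivide further to keep the pieces short. By \eqref{eq:duh}, $J_k$ is constant up to a bounded factor on each piece of $\Phi^k\Gamma$. Let $Y_k$ be the sum of $J_k^{-1}$ over the pieces.

Each $\Phi^{-j}S$, $j\ge0$, consists of disjoint simple piecewise smooth curves with $q\dot q<0$. A short enough unstable curve meets it at most twice. So a piece shorter than some $\delta_N$ has at most $2N+1$ descendants after $N$ steps. The longer pieces contribute at most $C|\Gamma|/\delta_N$ to $Y_k$. Hence
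\[Y_{k+N}\le C(2N+1)\Lambda^{-N}Y_k+C_N,\]
and taking $N$ large we see that $Y_k$ is bounded.

The points $z\in\Gamma$ with $\dist(\Phi^kz,S)<\epsilon$ therefore have total length $O(\epsilon)$. It follows that on a subset of positive length, $\dist(\Phi^kz,S)\ge c(1+k)^{-2}$ for all $k\ge0$. Along these orbits $\Phi$ is uniformly hyperbolic, and uniformly smooth on discs of that radius. Such points have local stable manifolds, and these form an absolutely continuous family \cite{KS},\cite{CM}. They fill a set of positive area whose orbits converge to $\cK$. This contradicts ergodicity \cite{Bu}.
\end{proof}

We next state the uncertainty principle which we need. We work on a disjoint union of copies of $\RR$, taking integrals and Fourier transforms copy by copy. For a probability measure $m$, a closed set $X$ and $r,\nu>0$, put
\[
\begin{gathered}
\pi_r(x)=r^{-1}\min\big(m[x,x+r],\,m[x+2r,x+3r]\big),\\
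\cD(r,\nu)=\{x:\text{every subinterval of $[x,x+3r]$ of length $\nu r$ meets }X\}.
\end{gathered}
\]
A sequence $m_j$ is \emph{porous} if there are closed sets $X_j$ with $m_j(X_j)\to1$ such that for every $\eta>0$ there is $\nu>0$ with
\begin{equation}\label{eq:por}
\limsup_{j\to\infty}\int_{\cD(r,\nu)}\pi_r\,dx\le\eta\qquad\text{for every }r>0 .
\end{equation}
Thus two separated lumps of mass usually have a gap between them.

\begin{prop}\label{p:up}
If $\|g_j\|_{L^2}=1$, the sequences $|g_j|^2dx$ and $|\hat g_j|^2d\xi$ cannot both be porous.
\end{prop}

\begin{proof}
We use Beurling's gap theorem \cite[Chapter VII]{Ko}. It states that a finite measure is zero if its Fourier transform vanishes on an interval and its support omits disjoint intervals $(a_i,b_i)\subset(1,\infty)$ with $\sum(b_i-a_i)^2/a_i^2=\infty$. By mollifying on both sides, it applies to tempered distributions when $b_i-a_i\ge ca_i\to\infty$.

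Suppose both sequences are porous. Let $m,X,\pi$ refer to $g=g_j$, and $\hat m,Y,\hat\pi$ to $\hat g$. We may assume that $\Pi(r)=\lim_j\int\hat\pi_r$ exists for all rational $r$.

Suppose first that $\Pi(r)\to0$ as $r\to\infty$. Let $g_\xi$ be the part of $g$ with frequencies in $[\xi,\xi+r]$. The function $r^{-1}\int g_{\xi+2r}\,\overline{g_\xi}\,d\xi$ has $L^1$ norm at most $(2\int\hat\pi_r)^{1/2}$. It is obtained from $|g|^2$ by the Fourier multiplier $(1-|\tau-2r|/r)_+$. A partition of unity shows that for $\hat\phi\in C_c^\infty(\RR\setminus0)$,
\[\lim_{\rho\to0}\ \limsup_j\ \|\rho^{-1}\phi(\cdot/\rho)*m\|_{L^1}=0\qquad(\rho\text{ rational}).\]
By density this holds for all $\phi\in L^1$ of mean zero. Take $\nu$ from \eqref{eq:por} with $\eta=1/2$, and an integer $N\ge2/\nu$. For small $\rho$ and large $j$, the probability densities
\[x\longmapsto(N/\rho)\,m[x+i\rho/N,\,x+(i+1)\rho/N],\qquad0\le i<3N,\]
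are so close in $L^1$ that their minimum has integral at least $3/4$. This minimum is at most $\pi_\rho$. Off $\cD(\rho,\nu)$ one of the intervals misses $X$, so its integral there is at most $3Nm(X^c)\to0$. This contradicts \eqref{eq:por}.

Otherwise $\Pi(r_i)\ge2c>0$ for some $r_i\to\infty$. Take $\nu$ from \eqref{eq:por} for $\hat m$, with $\eta=c$. The points within $3r_i$ of a gap of $Y$ of length $\nu r_i$ then have $\hat m$-measure at least $c-o(1)$.

Choose $w=(x,\xi)$ at random with density $|\cV g|^2/2\pi$. Its marginals are $m$ and $\hat m$ convolved with a fixed Gaussian. Translate $g$ by $-w$ in phase space, and divide by a constant, to get a function $G$ with $\cV G(0)=1$. If the same operation takes another function $g'$ to $G'$, then
\[\mathbb E\,|\cV G'(w')|^2\le\|g'\|^2\qquad\text{for every }w'.\]
With $g'=g$, this shows that $G$ is bounded in mean square in $\cH^{-2}$, which is compactly embedded in $\cH^{-3}$. So $(G,X-x,Y-\xi)$ converges in law along a subsequence, for local Hausdorff convergence of closed sets. Call the limit $(G_\infty,X_\infty,Y_\infty)$. Taking $g'=1_{X^c}g$, and then $\hat g'=1_{Y^c}\hat g$, we see that almost surely
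\[G_\infty\ne0,\qquad\supp G_\infty\subset X_\infty,\qquad\supp\hat G_\infty\subset Y_\infty .\]

Having a gap of length $\nu r_i$ in $[-5r_i,5r_i]$ is a closed condition. So $Y_\infty$ has one with probability at least $c/2$ for each large $i$, and with probability at least $c/2$ this happens for infinitely many $i$. In that case Beurling's theorem forces $\supp G_\infty=X_\infty=\RR$.

Hence there are $\phi_\pm\in C_c^\infty(\pm(\frac12,\frac32))$ and $c'>0$ such that, with probability at least $2c'$, $X_\infty=\RR$ and $|\ang{G_\infty,\phi_\pm}|>1$. For any $\nu'>0$ and large $j$ it follows that, with probability at least $c'$,
\[x-\tfrac32\in\cD(1,\nu'),\qquad|\cV g(x,\xi)|\le\min_\pm\Big|\int g(x+t)e^{-i\xi t}\,\overline{\phi_\pm(t)}\,dt\Big| .\]
Integrating in $\xi$ by Plancherel's theorem gives $c'\le C\int_{\cD(1,\nu')}\pi_1$, with $C$ independent of $\nu'$. This again contradicts \eqref{eq:por}.
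\end{proof}

\begin{prop}\label{p:hyp}
Let $\cK$ be a hyperbolic set with a compact neighbourhood $\cN$. If $\mu_h(O)=o(1/\log\lambda)$ for every compact $O\subset\cN\setminus\cK$, then $\mu(\cK)=0$.
\end{prop}

\begin{proof}
Suppose not. We shrink $\cN$, restrict the measures to it, and rescale $u$ so that $\mu_h(\cN)=1$. Constants do not depend on the parameters $\eta,\delta,\nu,r$ introduced below, unless we say so.

\smallskip
\emph{Step 1: a random orbit.} Proposition \ref{p:prop}(b) and a cutoff near $\cK$ give
\[\Big|\int(b-b\circ\Phi)\,d\mu_h\Big|\le C\sqrt h\,{\rm Lip}(b)+\epsilon_h\sup|b|,\qquad0<\epsilon_h=o(1/\log\lambda).\]
We apply Kantorovich duality for the metric $\min(|z-z'|/\sqrt h,1/\epsilon_h)$. It gives a coupling of $\Phi_*\mu_h$ and $\mu_h$ at bounded mean distance. Iterating the coupling gives a stationary Markov chain $(Z_k)_{k\in\mathbb Z}$ with marginal $\mu_h$ and
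\begin{equation}\label{eq:jump}
\PP\big(|Z_{k+1}-\Phi Z_k|>t\sqrt h\big)\le C/t+C\epsilon_h .
\end{equation}

\smallskip
\emph{Step 2: the mass near $S$.} By recurrence, $\mu|_S$ is carried by $\bigcup_{k\ge1}S\cap\Phi^kS$. This set is countable, because $\Phi^kS$ is made of unstable arcs. Atoms of $\mu$ are periodic. So for $\eta>0$ there is a finite union $\cO\subset\cK$ of periodic orbits, possibly empty, with $\mu(S\setminus\cO)<\eta$. We claim that for a small $c_0$ depending only on $\cK$, for all small $\delta$, and for all $L$,
\begin{equation}\label{eq:S}
\limsup_{h\to0}\mu_h\big\{\dist(z,S)\le\min(\delta,\,c_0\dist(z,\cO))+L\sqrt h\big\}\le2\eta .
\end{equation}

Away from $\cO$ this is weak convergence. Within $L'\sqrt h$ of $\cO$ we have Proposition \ref{p:per}. Let $H$ be the part of the set in \eqref{eq:S} with $L'\sqrt h\le\dist(z,\cO)\le\delta'$. The displacement of a point of $H$ from $\cO$ is nearly tangent to $S$. Its images under the tangent maps lie in $\cC$, and so make a definite angle with $S$.

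Fix $N$, and take $L'$ large and $\delta'$ small. A path starting in $H$, with jumps at most $\sqrt{L'h}$, cannot return to $H$ in the next $N$ steps. By stationarity and \eqref{eq:jump}, $\mu_h(H)\le1/N+CN/\sqrt{L'}+o(1)$. This proves \eqref{eq:S}. In particular $\mu_h\{\dist(\Phi^kz,S)\le L\sqrt h\}\to0$ for fixed $k$ and $L$.

\smallskip
\emph{Step 3: local wave functions.} Choose parameters $n\ll\ell\ll n'\ll L$, each sufficiently large in terms of the previous ones, and let them tend to infinity sufficiently slowly as $h\to0$. Cover $\cN$ by a grid of squares $Q$ of side $\ell\sqrt h$. Place the grid so that the points within $\sqrt{\ell h}$ of the edges have mass $O(\ell^{-1/2})$. Keep the squares whose centres $z_Q$ satisfy $\Phi^kz_Q\in\cN$ and $\dist(\Phi^kz_Q,S)\ge L\sqrt h$ for $|k|\le n'$. By Step 2 they carry mass $1-o(1)$. Put $g_Q=\cV^*(1_QW_{z_Q})$.

Up to an operator of norm $o(1)$, $K^n$ maps functions supported in the inner part of $Q$ to functions supported in $\Phi^nQ$. So Proposition \ref{p:prop}(a),(c) gives
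\begin{equation}\label{eq:tile}
\sum_Q\big\|1_{\Phi^nQ}W_{\Phi^nz_Q}-\cV U_Qg_Q\big\|^2\to0 ,
\end{equation}
where $U_Q$ quantizes $d\Phi^n(z_Q)$, with a suitable phase. The same holds for $-n$. In particular $\sum\|g_Q\|^2\to1$.

Let $x$ and $\xi$ be the linear forms $\dot q\circ d\Phi^{n'}(z_Q)$ and $\dot q\circ d\Phi^{-n'}(z_Q)$, normalized to length one. In midpoint coordinates the two coefficients of each form are comparable. They have equal signs for $x$ and opposite signs for $\xi$. After multiplying $\xi$ by a factor of size $\asymp1$, these are symplectic coordinates. We apply a metaplectic operator to $g_Q$ so that they become position and frequency.

If $Z_n=\Phi^nz_Q+\sqrt hw\in\Phi^nQ$, we say that the path \emph{belongs to} $Q$, and put $\hat x(Z)=x((d\Phi^n)^{-1}w)$. This linear form in $w$ has norm $O(J_n^{-1})$. It therefore pushes $|\cV U_Qg_Q|^2dw/2\pi$ forward to $|g_Q(x)|^2dx$ convolved with a Gaussian of width $o(1)$. By \eqref{eq:tile}, the path can be coupled to a point $(Q,x)$ drawn from the normalized measure $\sum|g_Q(x)|^2dx$, so that with probability $1-o(1)$
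\begin{equation}\label{eq:couple}
Z\text{ belongs to }Q\quad\text{and}\quad\hat x(Z)=x+o(1).
\end{equation}

We will show that this measure is porous. The same argument with time reversed applies to $\sum|\hat g_Q|^2d\xi$, and then Proposition \ref{p:up} gives a contradiction.

Call a path \emph{calm} if it belongs to one of our squares and, for $0\le k\le C\log\lambda$,
\[|Z_{k+1}-\Phi Z_k|\le(k+n)^2\sqrt h,\qquad\dist(Z_k,\cK)\le\epsilon'_h .\]
If $\epsilon_h'\to0$ slowly, then \eqref{eq:jump} and the hypothesis show that a path is calm with probability $1-o(1)$. On the line labelled $Q$, let $X$ be a closed $o(1)$-neighbourhood of the values of $\hat x$ on calm paths, with the $o(1)$ of \eqref{eq:couple}. Then $X$ has measure $1-o(1)$.

\smallskip
\emph{Step 4: porosity.} Fix $\eta$ and $\cO$ as in Step 2, then a small $\delta$, and then a small $\nu$. Let $r>0$ be fixed, and put $r_k=r\sqrt h\,J_k$. Call a calm path \emph{unlucky} if for some $k\le C\log\lambda$ one of the following holds:
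\begin{itemize}
\item[(A)] $\dist(Z_k,S)\asymp r_k\le C\delta$ and $\dist(Z_k,S)\le c_0\dist(Z_k,\cO)$;
\item[(B)] $r_k\asymp\delta$ and $\delta/C_\cO\le\dist(Z_k,\cO)\le C_\cO\delta$.
\end{itemize}
The constants are those produced below, and only $C_\cO$ depends on $\cO$.

To estimate the probability, shift the time $k$ to $0$. Then $J_k$ becomes $\|A_{-1}\cdots A_{-k}\|$, which grows geometrically in $k$. So for a given shifted path, only boundedly many $k$ make $r_k$ comparable to $\dist(Z_0,S)$ or to $\delta$. Summing over $k$ and using \eqref{eq:S}, we get for small $\delta$
\begin{equation}\label{eq:unl}
\limsup_{h\to0}\PP(\text{unlucky})\le C\eta+C\mu\{0<\dist(z,\cO)\le C_\cO\delta\}\le C\eta .
\end{equation}

We claim that the following holds for small $h$. \emph{Let $Z^0,\dots,Z^I$ be calm paths belonging to one square. Suppose that the increments $\alpha_i=\hat x(Z^{i+1})-\hat x(Z^i)$ lie in $[\nu r,10\nu r]$ and have sum in $[r/2,4r]$. Then $Z^0$ or $Z^I$ is unlucky.}

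Put $\Delta^i_k=Z_k^{i+1}-Z_k^i$. Fix a bounded $y_0\in\cC$ with $x(y_0)=1$, and let $y_k=A_{k-1}\cdots A_0y_0$ along $Z^0$. Up to time $n'$ all the paths stay within $o(L\sqrt h)$ of the orbit of $z_Q$, and the motion is linear up to $o(\sqrt h)$. The jumps after time $n$ change the $x$ coordinate by $O(\sum_{k\ge n}(k+n)^2/J_k)=o(1)$. Components along the images of $\ker x$ are contracted up to time $n'$, and $J_{n'}$ is large compared with $\ell$ and the sum of the jumps. Hence $\Delta^i_{n'}=\sqrt h\,(\alpha_iy_{n'}+o(J_{n'}))$.

As long as $r_k\le\delta$ and the polygon $Z_k^0,\dots,Z_k^I$ has not met $S$,
\[\Delta^i_{k+1}=A_k\Delta^i_k+O\big(r_k|\Delta_k^i|+(k+n)^2\sqrt h\big).\]
Since $\sum r_k\le C\delta$, induction and \eqref{eq:duh} give
\[\Delta_k^i=\sqrt h\,\alpha_i\,(y_k+O(\delta J_k)).\]
So the polygon is an unstable curve of length $\asymp r_k$ with sides $\asymp\nu r_k$, and the $J_k$ of all the paths are comparable.

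If this went on until $r_k>\delta$, we would have an unstable curve of length $\asymp\delta$ within $C\nu\delta+\epsilon_h'$ of $\cK$. By Proposition \ref{p:curve} and compactness, that is impossible when $\nu$ is small in terms of $\delta$. So the polygon first meets $S$ at a time $m$ with $r_m\le\delta$. By transversality, one of its ends is at distance $\asymp r_m$ from $S$. If (A) fails for this end, the polygon lies within $Cr_m$ of a point $z_0\in\cO\cap S$.

Let $A$ be the tangent map over a period of $z_0$. We need the following fact: if $w-w'\in\cC$ and the segment $[w,w']$ meets the tangent line of $S$, then some $A^jw$ or $A^jw'$ lies in $\cC$.

To see this, let $\mathcal E_j$ be the set of nonzero $w$ with $A^jw\notin\cC$. These sets decrease. The set $\mathcal E_0$ consists of two opposite quadrants, so each $\mathcal E_j=A^{-j}\mathcal E_0$ consists of two sectors. If those of $\mathcal E_1$ lie in different quadrants, so do those of every $\mathcal E_j$. If they lie in one quadrant, then $\mathcal E=\bigcap\mathcal E_j$ is the intersection of the nested preimages of that quadrant. In both cases $\mathcal E$ meets each quadrant in a convex set. Suppose $w,w'\in\mathcal E\cup\{0\}$ and $w-w'\in\cC$. Then both are nonzero and lie in the same quadrant, so $[w,w']\subset\mathcal E$. But the tangent line of $S$ misses $\mathcal E$, which proves the fact.

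We apply it to the ends of the polygon, measured from $z_0$ in units of $r_m$. They are within $O(\delta)$ of a compact set of such pairs $(w,w')$. So for one of the two end paths, after a bounded number of steps, $\Delta_k=Z_k-\Phi^{k-m}z_0$ lies in $\cC$ and has size comparable to $r_k$. Here the bounds depend on $\cO$. Every point of $\cO$ is either on $S$ or at a fixed distance from it. So on either side of $S$,
\[\Delta_{k+1}=A_k\Delta_k+O\big(|\Delta_k|^2+(k+n)^2\sqrt h\big),\]
with $A_k$ taken along that path. By \eqref{eq:duh}, $|\Delta_k|$ remains comparable to $r_k$ from time $m$ until $r_k$ reaches $\delta$. Then (B) holds, and the claim is proved.

Finally, let $x\in\cD(r,\nu)$. Suppose that both $[x,x+r]$ and $[x+2r,x+3r]$ contained points related by \eqref{eq:couple} to calm paths which are not unlucky. The definition of $\cD(r,\nu)$ would let us join those paths by a string as in the claim, which is impossible. So one of the two intervals receives all its mass from outcomes in which the path is not calm, is unlucky, or violates \eqref{eq:couple}. Integrating in $x$ and using \eqref{eq:unl} gives $\limsup\int_{\cD(r,\nu)}\pi_r\le C\eta$. Since $\nu$ does not depend on $r$, this is \eqref{eq:por}.
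\end{proof}

We can now give the precise form of the theorem.

\begin{thmp}
Let $\omega\subset\RR^2$ be an open set which meets both $R$ and $\partial\Omega$. There is a constant $C$, depending only on $a$ and $\omega$, such that for every $\lambda\ge0$ and every $u\in H^2\cap H_0^1(\Omega)$ with $(-\Delta-\lambda^2)u=f$,
\[\int_\Omega|u|^2\le C\Big(\int_\Omega|f|^2+\log(2+\lambda)\int_{\omega\cap\Omega}|u|^2\Big).\]
If $\omega$ also meets every billiard orbit other than the bouncing ball orbits, the logarithm can be omitted. In particular, for every nonempty open interval $I\subset(-a,a)$,
\begin{equation}\label{eq:strip}
\int_\Omega|u|^2\le C\Big(\int_\Omega|f|^2+\int_{I\times(-1,1)}|u|^2\Big).
\end{equation}
\end{thmp}

\begin{proof}
If the estimate fails, there is a sequence with $\|u\|=1$ for which the expression in parentheses tends to $0$. Were $\lambda$ bounded, a limit would be an eigenfunction vanishing on an open set, which analyticity forbids. So $\lambda\to\infty$. We show that $\mu=0$, and then that this is absurd.

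Let $\cK$ be the set of lines outside $\cB$ whose whole orbit avoids $\omega$. An orbit close to $\cB$, but not in it, crosses $R$ almost vertically; near $x=\pm a$ this follows from \eqref{eq:rec2}. So it meets $\omega$. An orbit starting almost tangentially keeps its angle along an arc and its slope along a flat side. It creeps around the whole boundary, and also meets $\omega$. Hence $\cK$ is compact, and is a hyperbolic set.

By \eqref{eq:hole} and Proposition \ref{p:prop}(b), every compact $O\subset M\setminus(\cK\cup\cB)$ satisfies
\[\mu_h(O)\le C\|u\|^2_{L^2(\omega\cap\Omega)}+C\sqrt h .\]
In the case with the logarithm, Proposition \ref{p:hyp} gives $\mu(\cK)=0$. In the other case $\cK$ is empty. So $\mu$ is carried by $\cB$.

For the bouncing ball orbits inside $R$ we argue as in \cite{BZ04},\cite{BZ05}. Extend $u|_R$ by odd reflection to a flat cylinder. Its semiclassical measure is invariant under the geodesic flow and vanishes over $\omega\cap R$. So for some interval $I_0$ and some $\epsilon>0$,
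\[\sum_{|h\eta_k-1|\le\epsilon}\|u_k\|^2_{L^2(I_0)}\to0 .\]
If $\xi_k^2\ge-T^2$, variation of constants gives $\|u_k\|\le C_T(\|u_k\|_{L^2(I_0)}+\|f_k\|)$. If $\kappa_k>T\ge1$, then \eqref{eq:ev} gives
\begin{equation}\label{eq:ell}
\|u_k\|_{L^2(I_1)}\le C_{I_1}T^{-2}\rho_k,\qquad I_1\Subset(-a,a).
\end{equation}
Hence the part of $u$ with $|h\eta_k-1|\le\epsilon$ tends to $0$ in $L^2_{\rm loc}(R)$. For lines close to a vertical chord of $R$, the other modes contribute $O(h^\infty)$ to the last term of \eqref{eq:green}, by integration by parts in $y$. So $\mu$ vanishes near these lines. Proposition \ref{p:edge} disposes of the two remaining orbits, and $\mu=0$.

Applying \eqref{eq:rec} to Gaussian packets, we now get $b(hD_s)\psi\to0$ for every $b\in C_c^\infty(-1,1)$. On a small disc in $\Omega$, Green's representation and the asymptotics of the Hankel function give
\[u(X)=c\,h^{-1/2}\int|X-\gamma(s)|^{-1/2}e^{i|X-\gamma(s)|/h}\psi(s)\,ds+o(1).\]
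This operator is uniformly bounded on $L^2$, by H\"ormander's estimate for nondegenerate oscillatory integrals on each smooth arc. By convexity, the $s$-derivative of the phase lies in a compact subset of $(-1,1)$. If $b=1$ near that set, two integrations by parts show that the composition with $1-b(hD_s)$ has Hilbert--Schmidt norm $O(h)$. So $u\to0$ in $L^2_{\rm loc}(\Omega)$, and $|u|^2dX$ converges to a probability measure $m$ on $\partial\Omega$.

Let $\mathcal T$ be the limit of $h^2\re\nabla u\otimes\nabla\bar u$, and let $m_1$ be the limit of $|\psi|^2ds$. Since $h^2|\nabla u|^2-|u|^2\to0$ weakly, $\mathcal T$ is nonnegative with trace $m$. Rellich's identity gives $\int\nabla Y:d\mathcal T=\frac12\int Y\cdot n\,dm_1$ for vector fields $Y$. Taking $Y=\rho\nabla\rho$ near the boundary, with $\rho$ the distance to it, we get $\mathcal T=\gamma'\otimes\gamma'\,m$. The identity then says that $(m\gamma')'=-\frac12n\,m_1$. So $m\gamma'$ has bounded variation, and
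\[m'=\gamma''\cdot m\gamma'+\gamma'\cdot(m\gamma')'=0 .\]
Thus $m$ is a multiple of arc length. It vanishes on $\omega\cap\partial\Omega$, so $m=0$. This is the contradiction.

Estimate \eqref{eq:strip} is the case $\omega=I\times\RR$, since every orbit outside $\cB$ crosses the rectangle.
\end{proof}

Part (ii) of the first theorem is the case $f=0$. For part (i) we use \eqref{eq:strip} with $I=(-a/2,a/2)$. By \eqref{eq:ell}, for a large fixed $T$ the modes with $\xi_k^2\ge-T^2$ satisfy $\sum\|u_k\|^2\ge c$. Consider a real solution of $v''+\xi^2v=0$, $\xi^2\ge-T^2$, normalized in $L^2(-a,a)$. It satisfies $v^2+(v')^2/\ang{|\xi|}^2\ge c$ and has $O(\ang{|\xi|})$ intervals of monotonicity. So $\{|v|\le t\}$ has measure $O(t)$, and $\int_Ev^2\ge c|E|^3$. Summing over the real and imaginary parts of these $u_k$ gives (i).

We end with two remarks. By \cite{BZ04},\cite{Mi}, the estimate \eqref{eq:strip} implies that the Schr\"odinger equation in the stadium is exactly controllable, in some time, from any one vertical strip of $R$. Secondly, the logarithm and the requirement that $\omega$ meet $\partial\Omega$ both serve to confine the argument to a compact set of uniformly hyperbolic rays, away from those which creep along the boundary. We do not know how to remove either of them, so the uniform bound for an arbitrary open set meeting $R$ is left open.

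\begin{thebibliography}{99}
\bibitem{BD} J. Bourgain and S. Dyatlov, Spectral gaps without the pressure condition, Ann. of Math. 187 (2018).
\bibitem{Bu} L. A. Bunimovich, On the ergodic properties of nowhere dispersing billiards, Comm. Math. Phys. 65 (1979).
\bibitem{BHW} N. Burq, A. Hassell and J. Wunsch, Spreading of quasimodes in the Bunimovich stadium, Proc. Amer. Math. Soc. 135 (2007).
\bibitem{BZ04} N. Burq and M. Zworski, Geometric control in the presence of a black box, J. Amer. Math. Soc. 17 (2004).
\bibitem{BZ05} N. Burq and M. Zworski, Bouncing ball modes and quantum chaos, SIAM Rev. 47 (2005).
\bibitem{CM} N. Chernov and R. Markarian, \emph{Chaotic billiards}, Amer. Math. Soc., 2006.
\bibitem{CD} T. J. Christiansen and K. Datchev, Resolvent estimates, wave decay, and resonance-free regions for star-shaped waveguides, arXiv:1910.01038.
\bibitem{Ch} H. Christianson, A non-concentration estimate for partially rectangular billiards, arXiv:1305.4653.
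\bibitem{DJ} S. Dyatlov and L. Jin, Semiclassical measures on hyperbolic surfaces have full support, Acta Math. 220 (2018).
\bibitem{DJN} S. Dyatlov, L. Jin and S. Nonnenmacher, Control of eigenfunctions on surfaces of variable curvature, J. Amer. Math. Soc. 35 (2022).
\bibitem{GL} P. G\'erard and \'E. Leichtnam, Ergodic properties of eigenfunctions for the Dirichlet problem, Duke Math. J. 71 (1993).
\bibitem{GP} F. Golse and T. Paul, The Schr\"odinger equation in the mean-field and semiclassical regime, Arch. Ration. Mech. Anal. 223 (2017).
\bibitem{Ha} A. Hassell, Ergodic billiards that are not quantum unique ergodic, with an appendix by A. Hassell and L. Hillairet, Ann. of Math. 171 (2010).
\bibitem{HM} L. Hillairet and J. L. Marzuola, Nonconcentration in partially rectangular billiards, Anal. PDE 5 (2012).
\bibitem{KS} A. Katok and J.-M. Strelcyn, \emph{Invariant manifolds, entropy and billiards; smooth maps with singularities}, Lecture Notes in Math. 1222, Springer, 1986.
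\bibitem{Ko} P. Koosis, \emph{The logarithmic integral I}, Cambridge Univ. Press, 1988.
\bibitem{LZ} Z. Li and M. Zworski, Bouncing-ball modes in ergodic billiards, arXiv:2609.36501.
\bibitem{Mi} L. Miller, Controllability cost of conservative systems: resolvent condition and transmutation, J. Funct. Anal. 218 (2005).
\bibitem{Va} L. Vacossin, Spectral gap for obstacle scattering in dimension 2, Anal. PDE 17 (2024).
\bibitem{Wo} M. Wojtkowski, Principles for the design of billiards with nonvanishing Lyapunov exponents, Comm. Math. Phys. 105 (1986).
\bibitem{ZZ} S. Zelditch and M. Zworski, Ergodicity of eigenfunctions for ergodic billiards, Comm. Math. Phys. 175 (1996).
\end{thebibliography}
\end{document}
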